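\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand\E{\mathbb E}
\newcommand\Prob{\mathbb P}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathcal T}
\newcommand\F{\mathcal F}
\newcommand\Cc{\mathcal C}
\newcommand\K{\mathcal K}
\newcommand\M{\mathcal M}

\begin{document}
\title[Multifractality of stochastic shell models]{Stochastic inviscid shell models:\\ anomalous scaling and the multifractal formalism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the small-scale statistics of the inviscid GOY and Sabra
models with conservative multiplicative noise. For every non-zero finite
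energy datum and every noise intensity, the structure functions of all
orders $p>0$ follow exact asymptotic power laws. The exponents depend only
on the shell ratio and form a real analytic, strictly concave function. Its
Legendre transform gives the Hausdorff dimension of the set of times at
which the solution has a singularity of given strength, as in the
conjecture of Parisi and Frisch. The anomalous dissipation is a singular
continuous measure whose moments obey Kolmogorov's refined similarity law.
\end{abstract}

\maketitle

\section*{Introduction}

The velocity increments of a turbulent fluid are not self-similar. Their
moments are power laws whose exponents $\zeta(p)$ bend away from a straight
line, and energy is dissipated in rare, violent bursts. Two classical
hypotheses organize these observations. The refined similarity of
Kolmogorov~\cite{K62} ties $\zeta$ to the moments of the locally averaged
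dissipation. The multifractal model of Parisi and Frisch~\cite{PF,Frisch}
explains $\zeta$ by singularities of varying strength, carried by fractal
sets whose dimensions are given by a Legendre transform.

Shell models keep one complex amplitude $u_n$ for each wave number
$k_n=\lambda^n$. In simulations they show the same phenomena, and much of
their interest lies in the hope that the exponents of the structure
functions $\E|u_n|^p$ can be understood there first. We refer to
Biferale~\cite{Biferale} for a review.

\subsection*{Shell models and intermittency}
Barbato, Flandoli and Morandin~\cite{BFM1,BFM2} introduced a formally
conservative noise in the dyadic model, and Barbato and Morandin~\cite{BM}
did so for GOY and Sabra. The latter paper proves weak existence,
uniqueness in law, and loss of energy with positive probability. Its
analysis rests on second moments, which satisfy a closed equation after a
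change of measure, but which cannot detect intermittency.

Anomalous exponents have been computed perturbatively for the passive
scalar of Kraichnan~\cite{Kraichnan}, starting with Gaw\k edzki and
Kupiainen~\cite{GK} and Chertkov \emph{et al.}~\cite{CFKL}. Shell versions
of that linear model were studied by Wirth and Biferale~\cite{WB} and by
Benzi, Biferale and Wirth~\cite{BBW}, numerically and through a scaling
ansatz. Mailybaev~\cite{M22} proposed that the exponents of shell models
come from Perron--Frobenius eigenvalues associated with a hidden scaling
symmetry. Assuming that this symmetry is restored statistically, Mailybaev
and Thalabard~\cite{MT} and Mailybaev~\cite{M26} derived weak-noise
expansions, for a linear and a non-linear model respectively.

Rigorous results are available for models built to be solvable. Bianchi and
Morandin~\cite{BiM} obtained concave exponents and fractal dissipation for
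the constant solution of a tree model with inhomogeneous coefficients, and
Mailybaev~\cite{M21} constructed a shell model with explicit anomalous
exponents. For scalar transport in physical space, see the very recent
preprints~\cite{A1,A2}; we do not use them and have not compared methods.

\subsection*{Main results of the paper}
We prove the multifractal picture for the stochastic GOY and Sabra models
of~\cite{BM}, with no small parameter and no closure hypothesis.
Theorem~\ref{thm:main} gives a function $\zeta$, depending only on
$\lambda$, such that every non-zero Leray solution has the following
properties.

The first is \emph{anomalous scaling}. For all $p>0$ and $t>0$,
\[
\E|u_n(t)|^p\sim C_p(t)\,k_n^{-\zeta(p)},\qquad n\to\infty,
\]
with $0<C_p(t)<\infty$. The function $\zeta$ is real analytic and strictly
concave, with $\zeta(0+)=0$, $\zeta(2)=2$ and $\zeta(p)/p\to0$ as
$p\to\infty$. Joint moments of neighbouring shells have the same exponents
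and universal amplitude ratios.

The second is the \emph{Parisi--Frisch formula}. Let $h(t)$ be the
regularity exponent of $u(t)$. There is $h_*>0$ such that almost surely
$h(t)\ge h_*$ for all $t>0$, and
\[
\dim\{t:h(t)\le h\}=1+\tfrac12\inf_{p>0}\bigl(ph-\zeta(p)\bigr)
\qquad\text{for all }h>h_*.
\]
For $h<\zeta'(0+)$ the level set $\{t:h(t)=h\}$ has the same dimension.

The third concerns \emph{dissipation}. The energy is continuous and
strictly decreasing, with zero derivative at almost every time. It is lost
on a set of times of dimension $\zeta'(2)\in(0,1)$. The $q$-th moment of the
loss during a time $r$ is of order $r^{\zeta(2q)/2}$.

To our knowledge these properties had not been proved for any version of
the GOY or Sabra dynamics. The scope is as follows. The models are
unforced, the orders $p$ are positive, and $\zeta$ is characterized by an
eigenvalue problem, not by a closed formula. The noise of~\cite{BM}
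prevails over the non-linearity at small scales, and we show that it does
so even in the rare events that govern high moments. This is the reason for
universality. It also means that no conclusion about the deterministic
models follows.

\subsection*{Strategy and organization of the paper}
Section~\ref{sec:model} fixes the models. Section~\ref{sec:linear} studies
an auxiliary linear system on all integer shells. The key observation is
that its flow, cut into geometrically shrinking time windows before an
observation time and rescaled, is a product of independent, identically
distributed operators. In a suitable weighted space these operators are
compact.

Section~\ref{sec:products} proves a spectral gap for the transfer operators
of this product. It is an infinite-dimensional counterpart of a theorem of
Guivarc'h and Le Page~\cite{GL} on random matrices, and it also borrows the
idea of connecting blocks from Feng and Lau~\cite{FL}.
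Section~\ref{sec:structure} restores the large-scale boundary and obtains
the power laws.

Section~\ref{sec:spectrum} computes the singularity spectrum, using random
measures in the spirit of Kahane and Peyri\`ere~\cite{KP}.
Section~\ref{sec:dissipation} treats the dissipation.
Section~\ref{sec:applications} returns to GOY and Sabra through the
Girsanov transformation of~\cite{BM}, and shows that the density changes
the constants but not the power laws.

\section{Main model and definitions}\label{sec:model}

Let $\lambda>1$ and $k_n=\lambda^n$ for $n\ge1$, and set $k_n=0$, $u_n=0$ for
$n\le0$. Given real $a,b,c$ with $a+b+c=0$, the GOY and Sabra
non-linearities are, respectively,
\begin{align*}
B_n(u)&=i\bigl(ak_nu^*_{n+1}u^*_{n+2}+bk_{n-1}u^*_{n-1}u^*_{n+1}
+ck_{n-2}u^*_{n-1}u^*_{n-2}\bigr),\\
B_n(u)&=i\bigl(ak_nu^*_{n+1}u_{n+2}+bk_{n-1}u^*_{n-1}u_{n+1}
-ck_{n-2}u_{n-1}u_{n-2}\bigr).
\end{align*}
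In It\^o form the stochastic models of~\cite{BM} read, for $n\ge1$,
\begin{multline}\label{e:model}
du_n=B_n(u)\,dt
+i\sigma_1\bigl(k_nu^*_{n+1}dw_n-k_{n-1}u^*_{n-1}dw_{n-1}\bigr)\\
-i\sigma_2\bigl(k_nu_{n+1}dw_n'^*+k_{n-1}u_{n-1}dw'_{n-1}\bigr)
-\frac{\sigma^2}2(k_n^2+k_{n-1}^2)u_n\,dt .
\end{multline}
Here $\sigma^2=\sigma_1^2+\sigma_2^2$ and $\sigma_1>0$, while $\sigma_2=0$
for GOY and $\sigma_2>0$ for Sabra. The $w_n,w'_n$ are independent complex
Brownian motions, normalized throughout by $\E|w_n(t)|^2=t$. The last term
is the Stratonovich correction, so the energy $|u|_2^2=\sum_n|u_n|^2$ is
formally conserved.

\begin{definition}
A Leray solution with datum $u^0\in l^2$ is a weak solution
of~\eqref{e:model} with continuous adapted components such that almost
surely $|u(t)|_2\le|u^0|_2$ for all $t\ge0$.
\end{definition}

Existence and uniqueness in law are treated in~\cite{BM}. There the ratio
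$\sigma_1/\sigma_2$ for Sabra is prescribed, which we will not need. Our
results hold for any Leray solution.

\begin{definition}\label{def:h}
The regularity exponent at time $t$ is
\[
h(t)=\liminf_{n\to\infty}\frac{-\log|u_n(t)|}{n\log\lambda}
=\sup\Bigl\{s:\sum_{n\ge1}\lambda^{2sn}|u_n(t)|^2<\infty\Bigr\}.
\]
When the energy is continuous and non-increasing, the dissipation measure
is $\varepsilon([s,t])=|u(s)|_2^2-|u(t)|_2^2$.
\end{definition}

We write $\dim$ for Hausdorff dimension and set $\rho=\lambda^2$. Intervals
are never reduced to a point. In
Sections~\ref{sec:linear}--\ref{sec:dissipation} the non-linearity does not
appear, and $c,C$ denote positive constants that may change from line to
line.

\section{Auxiliary linear equation}\label{sec:linear}

For a \emph{boundary} $\ell\in\{1,0,-1,\dots\}\cup\{-\infty\}$, let
$\gamma_n=\rho^n$ if $n\ge\ell$ and $\gamma_n=0$ otherwise, and let
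$\pi_n=\gamma_{n-1}+\gamma_n$. With independent complex Brownian motions
$W_n$, consider
\begin{equation}\label{e:linear}
dv_n=\sqrt{\gamma_{n-1}}\,v_{n-1}dW_{n-1}-\sqrt{\gamma_n}\,v_{n+1}dW_n^*
-\tfrac12\pi_nv_n\,dt,\qquad n\in\Z .
\end{equation}
A datum $x\in l^2(\Z)$ is \emph{admissible} if $x_n=0$ for $n<\ell$. The unit
vectors of $l^2(\Z)$ are denoted by $e_n$.

We construct the flow by conditioning on the noise, as in Le Jan and
Raimond~\cite{LR}. Restrict~\eqref{e:linear} to $|n|\le N$, setting $v_n=0$
elsewhere. By It\^o's formula the truncated flow $\Phi^N_{s,t}$ is pathwise a
contraction of $l^2$. If $x$ is supported in $[-N,N]$, conditioning
$\Phi^{N+1}_{s,t}x$ on $(W_n)_{-N\le n<N}$ gives $\Phi^N_{s,t}x$. By
martingale convergence, $\Phi^N_{s,t}$ converges strongly, almost surely, to
a contraction $\Phi^\ell_{s,t}$. It depends only on the increments of $W$ in
$[s,t]$, and $\Phi^\ell_{s,t}\Phi^\ell_{r,s}=\Phi^\ell_{r,t}$ almost surely.
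The process $v(t)=\Phi^\ell_{0,t}x$ solves~\eqref{e:linear}, and we take its
version with continuous components.

The energies $X_n=|v_n|^2$ satisfy
\begin{equation}\label{e:energy}
dX_n=\gamma_{n-1}(X_{n-1}-X_n)dt+\gamma_n(X_{n+1}-X_n)dt+d\M_{n-1}-d\M_n,
\end{equation}
where the $\M_n$ are orthogonal continuous martingales with
$d\langle\M_n\rangle=2\gamma_nX_nX_{n+1}dt$. Passing to the limit from the
truncated systems, the matrix entries satisfy
\[
\E|\Phi^\ell_{0,t}(n,m)|^2=p_t(m,n).
\]
Here $p_t$ is the symmetric, minimal transition function of the chain that
jumps between $n$ and $n+1$ at rate $\gamma_n$. For $n\ge1$ its Green function
is the effective resistance to $+\infty$:
\begin{equation}\label{e:green}
\int_0^\infty p_t(m,n)\,dt\le\int_0^\infty p_t(n,n)\,dt
=\sum_{j\ge n}\rho^{-j}\le C\rho^{-n}.
\end{equation}

Each $e^{\pi_nt/2}v_n(t)$ is a martingale. If $v'$ is a second solution with
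the same noise and $n<m$, then $v_nv'_m-v_mv'_n$ is also a martingale after
multiplication by a deterministic exponential. Indeed, the only covariation
term occurs for $m=n+1$, and it equals $\gamma_n(v_nv'_m-v_mv'_n)dt$.

Let $(Sx)_n=x_{n+1}$. Brownian scaling gives the equality in law
\begin{equation}\label{e:scaling}
S^j\Phi^\ell_{s,t}S^{-j}\overset{d}=\Phi^{\ell-j}_{\rho^js,\rho^jt}.
\end{equation}
Thus, given the past $\F_s$, the process $S^jv(s+\rho^{-j}\,\cdot)$ is the
solution with boundary $\ell-j$ and datum $S^jv(s)$. We call this
\emph{passing to frame $j$ at time $s$}.

Now introduce the weights
\[
\bar\omega_n=\exp\bigl(-(n^-)^{3/2}\bigr),\qquad
\omega_n=(1+n^+)^{-2}\,\bar\omega_n,\qquad n^\pm=\max(\pm n,0).
\]
Let $H$ be the Hilbert space with norm
$\|x\|^2=\sum_n\omega_n^2|x_n|^2\le|x|_2^2$. The shift $S$ is bounded on $H$.
Operator norms refer to $H$, and $\Pi_K$ is the projection on the
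coordinates $|n|\le K$.

\begin{lemma}\label{lem:kernel}
Let $r,\bar t\ge1$. Uniformly in $\ell$ and in $t\in[1/\bar t,\bar t]$,
\begin{gather*}
\sum_{n,m}\frac{\bar\omega_{n-1}}{\omega_m}
\bigl\|\Phi^\ell_{0,t}(n,m)\bigr\|_{L^r}\le C,\\
\sum_{n,m}\frac{\bar\omega_{n-1}}{\omega_m}
\bigl\|\Phi^\ell_{0,t}(n,m)-\Phi^{-\infty}_{0,t}(n,m)\bigr\|_{L^r}
\le C\rho^{c\ell}.
\end{gather*}
\end{lemma}

\begin{proof}
We may assume $r\ge2$. The entries are bounded by one, so their $L^r$ norms
are at most $p_t(m,n)^{1/r}$. The semigroup $p_t$ is self-adjoint. Hence
$p_t(n,n)$ decreases in $t$, and $p_t(m,n)^2\le p_t(m,m)p_t(n,n)$.
By~\eqref{e:green},
\[
p_t(m,n)\le C\rho^{-(m^++n^+)/2}.
\]
Put $i=m^-$ and $j=n^-$. Realize the chain with an independent Poisson clock
on each bond. To go from $m$ to $n$, all the clocks in between must ring.
Keeping only the bonds on the negative axis, we get
\[
p_t(m,n)\le\bar t^{\,|i-j|}\rho^{-|i^2-j^2|/2}.
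\]
The geometric mean of these bounds shows that, for every $\theta>0$,
\[
\frac{\bar\omega_{n-1}}{\omega_m}\,p_t(m,n)^\theta
\le C\exp\bigl(-c(m^++n^+)+i^{3/2}-(j+1)^{3/2}+C|i-j|-c|i^2-j^2|\bigr).
\]
We have $i^{3/2}-(j+1)^{3/2}\le\frac32|i-j|\sqrt{i+j}-\sqrt j$. So the
exponent is at most $C-c(m^++n^+)-\sqrt j-|i-j|$, which proves the first
bound.

For the second, let $v=\Phi^{-\infty}_{0,\cdot}e_m$ and
$z=v-\Phi^\ell_{0,\cdot}e_m$, first in the truncated systems. Then $z$ solves
the equation with boundary $\ell$, forced by the noise and damping of the
bonds $n<\ell$ acting on $v$. These noises are independent of the others and
their rates are at most $\rho^\ell$. It\^o's formula therefore gives
$\E|z(t)|_2^2\le C\rho^\ell t$. Take the geometric mean of this estimate and
the previous ones, and sum as before.
\end{proof}

Consequently $S\Phi^\ell_{0,t}$ extends to a compact operator on $H$ whose
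norm has all moments, and
$\|S\Phi^\ell_{0,t}-\Pi_KS\Phi^\ell_{0,t}\Pi_K\|\to0$ in every $L^r$. For
$x\in H$ we define $\Phi^\ell_{0,t}x$ by the matrix. The lemma also shows
that its components of positive index are almost surely summable.

The next lemma provides all the irreducibility that we need.

\begin{lemma}\label{lem:support}
Let $t>0$, $\Phi=\Phi^\ell_{0,t}$ and $x,y\in H$. Then $\Phi x\in H$ almost
surely, and the following hold.
\begin{enumerate}[\hspace{1em}\it i.]
\item If $i,n\ge\ell$ and $\theta<e^{-\pi_it/2}|x_i|$, then
$\Prob(|(\Phi x)_n|>\theta)>0$.
\item If $\ell=-\infty$, the support of the law of $\Phi x$ contains every
finitely supported $z$ with $|z|_2<\sup_ie^{-\pi_it/2}|x_i|$.
\item If $\ell=-\infty$ and $x,y$ are linearly independent, the support of
the law of $(\Phi x,\Phi y)$ contains a point $(z,0)$ with $z\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $n\ge\ell$ and $\xi\in\mathbb C$, and let
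$Rx=\xi x_ne_{n+1}-\xi^*x_{n+1}e_n$. For $0<s<t$, let $v^s$ be obtained from
$v$ by giving $W_n$ the drift $\xi/(s\sqrt{\gamma_n})$ on $[t-s,t]$. This
adds the drift $s^{-1}Rv^s$ to~\eqref{e:linear} on that interval.

The generator $L$ of the chain satisfies $L(\omega^2)\le C\omega^2$. For
$m\le0$ this holds because
$\gamma_m\omega_{m+1}^2/\omega_m^2\le\rho^me^{3\sqrt{|m|}}$. For large $m$,
$L(\omega^2)_m$ is negative, because $\rho>1$ and the ratio of consecutive
differences of $\omega^2$ tends to one. Gronwall's lemma in the truncated
systems and Fatou's lemma give
\begin{equation}\label{e:weighted}
\E\|v^s(t)\|^2\le C\|x\|^2,\qquad x\in H,
\end{equation}
uniformly in $s$. The case $\xi=0$ shows that $\Phi x\in H$.

If $x\in l^2$, Duhamel's formula on $[t-s,t]$ shows that each component of
$v^s(t)$ converges in $L^2$ to that of $e^Rv(t)$ as $s\to0$. The components
are bounded by $|x|_2$ and $\sum\omega_m^2<\infty$, so the convergence holds
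in $L^2(\Omega;H)$. By~\eqref{e:weighted} it extends to all $x\in H$.

Let $\Sigma$ be the support of the law of $(\Phi x,\Phi y)$. By the
Cameron--Martin theorem the shifted pair also lies in $\Sigma$ almost
surely. Letting $s\to0$, we find that $\Sigma$ is invariant under
$(e^R,e^R)$. These rotations generate all special unitary maps $U$ of $l^2$
that act on finitely many coordinates $\ge\ell$. So $\Sigma$ is invariant
under every such $(U,U)$. Since $\E(\Phi x)_i=e^{-\pi_it/2}x_i$, exchanging
the coordinates $i$ and $n$, with a sign, proves \emph{i}.

Let $\ell=-\infty$, and take $(x',y')\in\Sigma$ with $x'_n,y'_n\to0$ as
$n\to+\infty$. The $l^2$ distance from $\Pi_Kx'$ to $\mathbb C\,\Pi_Ky'$
increases with $K$ to a limit $d$. Let $z$ be finitely supported with
$|z|_2<d$. For large $K$ and any $N>K$, there is $U$ acting on
$[-K,K]\cup\{N,N+1\}$ such that
\[
U\Pi_Ky'\in\mathbb Ce_N,\qquad
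U\Pi_Kx'\in z+\mathbb Ce_N+\mathbb Ce_{N+1}.
\]
Let $N\to\infty$, so that $\|e_N\|\to0$, and then let $K\to\infty$. We obtain
$(z,0)\in\Sigma$.

For \emph{ii}, take $y=0$ and choose $x'$ with
$|x'_i|\ge|\E(\Phi x)_i|$. For \emph{iii}, some minor $x_ny_m-x_my_n$ is
non-zero. The corresponding minor of $(\Phi x,\Phi y)$ then has non-zero
mean. So we can choose $x',y'$ linearly independent, and $d>0$.
\end{proof}

We also need to know that the amplitudes do not decay faster than
exponentially along the shells.

\begin{lemma}\label{lem:log}
If $\ell\le0$ and $x\in l^2$, then
$\E\log X_1(t)\ge\log|x_0|^2-3/t-(\rho+2)t$.
\end{lemma}

\begin{proof}
Let $g(s)=\cos^2(\pi s/2t)$ and $V=X_1+gX_0+\delta$, with $\delta>0$. Recall
that $\gamma_0=1$. By~\eqref{e:energy}, the drift of $\log V$ is
\begin{multline*}
\frac{(1-g)(X_0-X_1)+\gamma_1(X_2-X_1)+g\gamma_{-1}(X_{-1}-X_0)+g'X_0}V\\
-\frac{(1-g)^2X_0X_1+\gamma_1X_1X_2+g^2\gamma_{-1}X_{-1}X_0}{V^2}.
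\end{multline*}
The terms containing $X_2$ have non-negative sum, and so do those containing
$X_{-1}$. Since $V-(1-g)X_1\ge gX_0$, the drift is at least
\[
g(1-g)\frac{X_0^2}{V^2}+g'\frac{X_0}V-(\rho+2)
\ge-\frac{g'^2}{4g(1-g)}-(\rho+2)=-\frac{\pi^2}{4t^2}-(\rho+2).
\]
Integrate on $[0,t]$, take expectations and let $\delta\downarrow0$.
\end{proof}

\begin{corollary}\label{cor:finite}
If $x\ne0$ is admissible and $t>0$, the exponent $h(t)$ of $v$ is almost
surely finite.
\end{corollary}

\begin{proof}
Let $x_i\ne0$, and choose $j>i$ with $t>\rho^{-j}$. Applying
Lemma~\ref{lem:log} $j-i$ times, in rescaled form, we get
$\E\log X_j(t-\rho^{-j})>-\infty$. Next apply it in frame $m$ on
$[t-\rho^{-m},t-\rho^{-m-1}]$, for $j\le m<n-1$, and in frame $n-1$ on
$[t-\rho^{1-n},t]$. This yields $\E\log X_n(t)\ge-Cn$. As $X_n$ is bounded,
Fatou's lemma gives $\E h(t)<\infty$.
\end{proof}

\section{Products of random operators and scaling exponents}
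\label{sec:products}

Let $M_1,M_2,\dots$ be independent copies of
$M=S\Phi^{-\infty}_{0,1-1/\rho}$, and let $A_n=M_n\cdots M_1$.
By~\eqref{e:scaling}, $A_n$ has the law of
$S^n\Phi^{-\infty}_{0,1-\rho^{-n}}$. For $p>0$ the sequence
$a_n=\E\|A_n\|^p$ is submultiplicative, so we can define
\[
\kappa=\kappa(p)=\lim_na_n^{1/n}=\inf_na_n^{1/n},\qquad
\zeta(p)=-\frac{\log\kappa(p)}{\log\lambda}.
\]
Lemma~\ref{lem:log} gives $\E\log|(A_ne_0)_0|\ge-Cn$. By Jensen's inequality,
$\kappa(p)\ge e^{-Cp}>0$.

Let $\Cc_p$ be the space of continuous functions $f:H\to\mathbb C$ that are
bounded on the unit sphere and satisfy $f(zx)=|z|^pf(x)$ for
$z\in\mathbb C$. The \emph{transfer operator} is
\[
\T f(x)=\E f(Mx).
\]
Since $M$ is compact, $\T f$ is weakly continuous on bounded sets.

\begin{lemma}\label{lem:growth}
We have $\kappa^n\le a_n\le C\kappa^n$. If $f\in\Cc_p$ is non-negative and
not identically zero, then $\liminf_n\kappa^{-n}\T^nf(x)>0$ for all $x\ne0$.
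\end{lemma}

\begin{proof}
Write $\Pi=\Pi_K$ and $\delta_K=\E\|M-\Pi M\|^p+\E\|M-M\Pi\|^p$, so that
$\delta_K\to0$. Call an operator $A$ \emph{good} if
$\|\Pi A\Pi\|\ge\|A\|/2$, and let $d_n=\E[\|A_n\|^p;A_n\text{ good}]$. If $A$
is not good, then $\|A\|\le2\|A-\Pi A\|+2\|A-A\Pi\|$. Hence
\begin{equation}\label{e:bad}
a_n-d_n\le4^p\delta_Ka_{n-1}.
\end{equation}

Consider the cone $\K=\{x:\|\Pi x\|\ge\|x\|/4\}$. For unit vectors $x\in\K$
and $z\in\Pi H$ we claim that
\begin{equation}\label{e:connect}
\E\Bigl[\|Mx\|^p;\ Mx\ne0,\ \Bigl\|\frac{Mx}{\|Mx\|}-z\Bigr\|<\frac14\Bigr]
\ge c_K>0 .
\end{equation}
The left side is positive for every $x\ne0$, by Lemma~\ref{lem:support}. By
Fatou's lemma it is lower semicontinuous under weak convergence of $x$ and
convergence of $z$. Weak limits of unit vectors of $\K$ are non-zero, so the
claim follows by compactness.

If $A$ is good, choose a unit $z\in\Pi H$ with $\|\Pi Az\|\ge\|A\|/2$. Every
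unit $z'$ with $\|z'-z\|<1/4$ satisfies $\|\Pi Az'\|\ge\|A\|/4$, and thus
$Az'\in\K$. Taking $A=M_{n+1}\cdots M_2$ and using~\eqref{e:connect} for
$M_1$, we obtain
\begin{equation}\label{e:super}
\E\bigl[\|A_{n+1}x\|^p;\ A_{n+1}x\in\K\bigr]\ge4^{-p}c_Kd_n\|x\|^p,
\qquad x\in\K .
\end{equation}
Iteration gives $(4^{-p}c_Kd_n)^m\le a_{m(n+1)}$ for every $m$. Hence
$d_n\le C_K\kappa^n$. Choose $K$ with $4^p\delta_K\le\kappa/2$.
Then~\eqref{e:bad} gives $a_n\le C\kappa^n+\frac\kappa2a_{n-1}$, and so
$a_n\le C\kappa^n$.

We may now enlarge $K$ in~\eqref{e:bad} so that $d_n\ge\kappa^n/2$. By
Lemma~\ref{lem:support} and homogeneity, $\T f$ is positive away from zero.
Being weakly continuous, it is at least $c\|\cdot\|^p$ on $\K$. Also
$Mx\in\K\setminus\{0\}$ with positive probability.
Thus~\eqref{e:super} gives $\T^{n+3}f(x)\ge c(x)\kappa^n$ with $c(x)>0$.
\end{proof}

We will use the following consequence twice:
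\begin{equation}\label{e:defect}
f\in\Cc_p,\quad f\ge0,\quad\sum_n\kappa^{-n}\T^nf(e_0)<\infty
\qquad\Longrightarrow\qquad f=0 .
\end{equation}

Let $\|x\wedge y\|^2=\|x\|^2\|y\|^2-|\langle x,y\rangle|^2$, and let
$\wedge^2A$ be the exterior square of $A$. Fix $0<\alpha<\min(1,p/2)$. Let
$\Cc_p^\alpha$ consist of the $f\in\Cc_p$ for which
\[
|f|_\infty=\sup_{\|x\|=1}|f(x)|,\qquad
[f]_\alpha=\sup_{\|x\|=\|y\|=1}\frac{|f(x)-f(y)|}{\|x\wedge y\|^\alpha}
\]
are finite, with norm $\|f\|_\alpha=|f|_\infty+[f]_\alpha$. For unit vectors,
$\|x\wedge y\|\le\min_{|z|=1}\|x-zy\|\le\sqrt2\|x\wedge y\|$. So these are
just the functions of $\Cc_p$ that are $\alpha$-H\"older on the sphere, and
\begin{equation}\label{e:holder}
|f(x)-f(y)|\le C\|f\|_\alpha(\|x\|+\|y\|)^{p-\alpha}\|x-y\|^\alpha,
\qquad x,y\in H.
\end{equation}

\begin{lemma}\label{lem:contraction}
There is $\psi=\psi_p\in\Cc_p^\alpha$, positive away from zero, with
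$\T\psi=\kappa\psi$. Moreover
$\E\|\wedge^2A_n\|^{p/2}\le C(\theta\kappa)^n$ for some $\theta<1$.
\end{lemma}

\begin{proof}
By~\eqref{e:holder} and Lemma~\ref{lem:growth}, the functions
$\kappa^{-n}\T^n\|\cdot\|^p$ are bounded in $\Cc_p^\alpha$. Since $H$ is
separable, a subsequence of their Ces\`aro means converges pointwise to some
$\psi\in\Cc_p^\alpha$. Dominated convergence gives $\T\psi=\kappa\psi$, and
Lemma~\ref{lem:growth} gives positivity. In particular $\psi$ is weakly
continuous on bounded sets.

Put $g(x,y)=\sqrt{\psi(x)\psi(y)}$ and
$\Delta(x,y)=\kappa g(x,y)-\E g(Mx,My)$. By the Cauchy--Schwarz inequality,
$\Delta\ge0$. If $\Delta(x,y)=0$ with $x,y\ne0$, then $\psi(My)$ is almost
surely a fixed positive multiple of $\psi(Mx)$. By
Lemma~\ref{lem:support}\,\emph{iii}, this forces $x$ and $y$ to be parallel.

The function $\E\|Mx\wedge My\|^{p/2}$ vanishes on linearly dependent pairs.
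Like $\Delta$, it is jointly weakly continuous on bounded sets and
homogeneous of degree $p/2$ in each variable. By weak compactness, for each
$\delta>0$ there is $C_\delta$ with
\[
\E\|Mx\wedge My\|^{p/2}\le C_\delta\Delta(x,y)+\delta\|x\|^{p/2}\|y\|^{p/2}.
\]
A telescoping sum shows that
$\sum_n\kappa^{-n}\E\Delta(A_nx,A_ny)\le\kappa g(x,y)$. Together with
$a_n\le C\kappa^n$, this gives
$\kappa^{-n}\E\|A_nx\wedge A_ny\|^{p/2}\to0$ for all $x,y$. Next,
\[
\|\wedge^2A_n\|\le C_K\sum_{|i|,|j|\le K}\|A_ne_i\wedge A_ne_j\|
+2\|A_n\|\,\|A_n-A_n\Pi_K\|.
\]
The last term has moment of order $p/2$ at most $C\delta_K^{1/2}\kappa^n$.
Letting $n\to\infty$ and then $K\to\infty$, we get
$\kappa^{-n}\E\|\wedge^2A_n\|^{p/2}\to0$. This sequence is submultiplicative,
so it decays exponentially.
\end{proof}

\begin{theorem}\label{thm:gap}
On $\Cc_p^\alpha$, $\kappa$ is an algebraically simple eigenvalue of $\T$,
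and the rest of the spectrum lies in a disc of smaller radius. In
particular there is a bounded linear functional $\nu$ such that
\[
\kappa^{-n}\T^nf\to\nu(f)\psi\quad\text{in }\Cc_p^\alpha .
\]
If $f\ge0$ and $f\ne0$, then $\nu(f)>0$.
\end{theorem}

\begin{proof}
Let $A$ be an operator and let $x,y$ be unit vectors, labelled so that
$\|Ax\|\le\|Ay\|$. The distance $\|\cdot\wedge\cdot\|$ between the directions
of $Ax$ and $Ay$ is at most $\|\wedge^2A\|\,\|x\wedge y\|/\|Ax\|^2$.
Therefore
\begin{equation}\label{e:LY}
|f(Ax)-f(Ay)|\le\Bigl(C\|A\|^p|f|_\infty
+\|A\|^{p-2\alpha}\|\wedge^2A\|^\alpha[f]_\alpha\Bigr)\|x\wedge y\|^\alpha .
\end{equation}
By H\"older's inequality and the two preceding lemmas,
\[
\|\T^nf\|_\alpha\le C\kappa^n|f|_\infty
+C(\theta^{2\alpha/p}\kappa)^n\|f\|_\alpha .
\]
By~\eqref{e:holder}, $\T f(\Pi_Kx)\to\T f(x)$ as $K\to\infty$, uniformly for
$\|x\|\le1$ and $\|f\|_\alpha\le1$. By Arzel\`a--Ascoli, $\T$ maps the unit
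ball of $\Cc_p^\alpha$ to a set that is totally bounded for
$|\cdot|_\infty$. Hennion's theorem~\cite{Hennion} states that these two
properties bound the essential spectral radius by
$\theta^{2\alpha/p}\kappa<\kappa$. Moreover $\T/\kappa$ is power bounded, so
there are no Jordan blocks on the circle of radius $\kappa$.

Suppose $\T f=z\kappa f$ with $|z|=1$ and $f\ne0$. The function
$\T|f|-\kappa|f|$ is non-negative, and by telescoping it satisfies the
hypothesis of~\eqref{e:defect}. Hence it vanishes, and
$|\E f(Me_0)|=\E|f(Me_0)|$. Thus $f(Me_0)$ lies almost surely on one closed
ray from the origin. By Lemma~\ref{lem:support}\,\emph{ii}, homogeneity and
continuity, all values of $f$ lie on that ray. So $z=1$, and $f$ is a
multiple of a non-negative eigenfunction. By Lemma~\ref{lem:growth} such a
function does not vanish at $e_0$. The eigenspace is therefore
one-dimensional. The last assertion also follows from
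Lemma~\ref{lem:growth}.
\end{proof}

\begin{theorem}\label{thm:zeta}
The function $\zeta$ is real analytic, strictly concave and strictly
increasing on $(0,\infty)$. It satisfies $0<\zeta(p)\le Cp$, and
$\zeta(p)/p\to0$ as $p\to\infty$.
\end{theorem}

\begin{proof}
Identify $\Cc_p^\alpha$ with a space of functions on the unit sphere, which
does not depend on $p$. For $\operatorname{Re}z>2\alpha$ set
$\T_zf(x)=\E[\|Mx\|^zf(Mx/\|Mx\|)]$, the integrand being zero where $Mx=0$.
The proof of~\eqref{e:LY} shows that $\T_z$ is locally bounded in operator
norm. Each $\T_zf(x)$ is holomorphic in $z$. Cauchy's formula then shows that
$z\mapsto\T_z$ is holomorphic in operator norm. A simple isolated eigenvalue
depends analytically on such a parameter, so Theorem~\ref{thm:gap} gives the
analyticity of $\kappa$.

Let $p<q$ and $r=(p+q)/2$. The Cauchy--Schwarz inequality gives
$\kappa(r)^2\le\kappa(p)\kappa(q)$. Suppose equality holds. Then
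$g=\sqrt{\psi_p\psi_q}\in\Cc_r$ satisfies $\T g\le\kappa(r)g$. By telescoping
and~\eqref{e:defect}, $\T g=\kappa(r)g$. The equality case of Cauchy--Schwarz
now gives $\psi_p(Me_0)=c\,\psi_q(Me_0)$ almost surely. By
Lemma~\ref{lem:support}, $\psi_p(\theta e_0)=c\,\psi_q(\theta e_0)$ for all
small $\theta>0$. This is impossible, since the degrees of homogeneity
differ. Hence $\zeta$ is strictly concave.

We have already seen that $\zeta(p)\le Cp$. From $\|A_ne_0\|\le1$ and
Lemma~\ref{lem:growth} we get $\zeta\ge0$. A non-negative, strictly concave
function on $(0,\infty)$ is positive and strictly increasing.

Finally fix $n$. If $\|x\|\le1$ and $|x_0|\ge1/2$, then $e_0/6$ is in the
support of the law of $A_nx$, by Lemma~\ref{lem:support}\,\emph{ii} and
$\pi_0\le2$. By weak compactness and lower semicontinuity, the event
\[
\bigl\{|(A_nx)_0|>\|A_nx\|/2,\ \ \|A_nx\|>1/7\bigr\}
\]
has probability at least some $c_n>0$, uniformly over these $x$. Iterating,
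$\kappa(p)^n\ge c_n7^{-p}$ for all $p$. Thus
$\limsup_{p\to\infty}\zeta(p)/p\le\log7/(n\log\lambda)$, and $n$ is
arbitrary.
\end{proof}

\section{Structure functions}\label{sec:structure}

From now on $\ell$ is finite, $x$ is admissible and
$v=\Phi^\ell_{0,\cdot}x$. For an observation time $t\ge1$, put $t_0=0$ and
\[
t_j=t-\rho^{-j},\qquad Y_j=S^jv(t_j),\qquad j\ge1 .
\]
Times $t<1$ are reduced to this case by a change of frame.

\begin{theorem}\label{thm:structure}
Fix $p>0$ and $\bar t\ge1$. The following hold for $t\in[1,\bar t]$, with
constants independent of $\ell$, $t$ and $x$.
\begin{enumerate}[\hspace{1em}\it i.]
\item $\E\|Y_n\|^p+\E\|S^nv(t)\|^p\le C\kappa^n\|x\|^p$ for $n\ge1$.
\item There is $\Theta=\Theta_p(\ell,t,x)\ge0$ such that, for
$f\in\Cc_p^\alpha$,
\[
\kappa^{-n}\E f(Y_n)\to\nu(f)\Theta,\qquad
\kappa^{-n}\E f(S^nv(t))\to\bar\nu(f)\Theta .
\]
The functional $\bar\nu$ depends only on $\lambda$ and $p$, and it is positive
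on non-negative, non-zero functions.
\item For $\eta>0$ there are $\ell_0$ and $c>0$ such that
$\Theta\ge c\|x\|^p$ whenever $\ell\le\ell_0$ and $|x_0|\ge\eta\|x\|$.
\item $\Theta>0$ whenever $x\ne0$.
\end{enumerate}
\end{theorem}

\begin{proof}
By~\eqref{e:scaling}, $(Y_j)$ is a Markov chain with transition operators
\[
\T_jf(y)=\E f\bigl(S\Phi^{\ell-j}_{0,1-1/\rho}\,y\bigr).
\]
Lemma~\ref{lem:kernel} and~\eqref{e:holder} give
$\E\|Y_1\|^p\le C\|x\|^p$ and
$|(\T_j-\T)f|_\infty\le C\rho^{c(\ell-j)}\|f\|_\alpha$. We use the identity
\begin{equation}\label{e:telescope}
\E f(Y_n)=\E(\T^{n-1}f)(Y_1)
+\sum_{j=1}^{n-1}\E\bigl((\T_j-\T)\T^{n-1-j}f\bigr)(Y_j).
\end{equation}
Take $f=\|\cdot\|^p$ and $b_n=\kappa^{-n}\E\|Y_n\|^p$. By
Theorem~\ref{thm:gap},
\[
b_n\le C\|x\|^p+C\sum_{j<n}\rho^{-cj}b_j,
\]
and the discrete Gronwall lemma gives $b_n\le C\|x\|^p$. Dominated
convergence in~\eqref{e:telescope} now yields the first limit, with
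\begin{equation}\label{e:Theta}
\begin{split}
\Theta&=\kappa^{-1}\E\psi(Y_1)
+\sum_{j\ge1}\kappa^{-j-1}\E\bigl((\T_j-\T)\psi\bigr)(Y_j)\\
&=\kappa^{-1}\E\psi(Y_1)+O(\rho^{c\ell}\|x\|^p).
\end{split}
\end{equation}
For $n\ge2$, given $Y_{n-1}$, the vector $S^nv(t)$ has the law of
$S\Phi^{\ell-n+1}_{0,1}Y_{n-1}$. Lemma~\ref{lem:kernel} then completes
\emph{i} and \emph{ii}, with $\bar\nu(f)=\kappa^{-1}\nu(F)$ and
$F(y)=\E f(S\Phi^{-\infty}_{0,1}y)$. Positivity of $\bar\nu$ follows from
Lemma~\ref{lem:support}.

For \emph{iii}, let $\|x\|=1$. The component $(Y_1)_{-1}=v_0(t_1)$ has mean
of modulus at least $e^{-\bar t}\eta$, while $\E\|Y_1\|^2\le C$. By the
Paley--Zygmund and Chebyshev inequalities, with probability at least $c$ we
have $|(Y_1)_{-1}|\ge c$ and $\|Y_1\|\le C$. On this weakly compact set $\psi$
is bounded below. So \emph{iii} follows from~\eqref{e:Theta}.

For \emph{iv}, passing to frame $j$ at time $t_j$ gives
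\[
\Theta_p(\ell,t,x)=\kappa^{-j}\,\E\,\Theta_p(\ell-j,1,Y_j).
\]
We have $\|Y_j\|\le|x|_2$. By Lemma~\ref{lem:support}\,\emph{i}, there is
$\theta>0$, independent of $j$, such that $|(Y_j)_0|>\theta$ with positive
probability. Apply \emph{iii} with $\eta=\theta/|x|_2$ and $j$ large.
\end{proof}

\begin{corollary}\label{cor:two}
We have $\zeta(2)=2$.
\end{corollary}

\begin{proof}
Take $\ell=1$ and $x=e_1$. By Theorem~\ref{thm:structure} and Fatou's lemma,
$\int_1^2\E X_n\,ds\ge c\kappa(2)^n$ for large $n$. So~\eqref{e:green} gives
$\kappa(2)\le1/\rho$. Summing~\eqref{e:energy} over the shells up to $n$,
\begin{equation}\label{e:flux}
\E|v(1)|_2^2-\E|v(t)|_2^2=\lim_n\rho^n\int_1^t\E(X_n-X_{n+1})\,ds .
\end{equation}
If $\kappa(2)<1/\rho$, this vanishes for every $t\ge1$. But
$\E|v(t)|_2^2=\sum_np_t(1,n)$ is positive at $t=1$, and it is integrable in
$t$ by~\eqref{e:green}. It cannot be constant on $[1,\infty)$.
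\end{proof}

We need two refinements. The first is a bound that is uniform over a short
time interval.

\begin{lemma}\label{lem:sup}
If $r>0$, $j\ge2$ and $J\subset[1,\bar t]$ is an interval of length at most
$\rho^{-j}$, then
\[
\E\sup_{s\in J}\|S^jv(s)\|^r\le C\kappa(r)^j\|x\|^r .
\]
\end{lemma}

\begin{proof}
Let $t=\inf J$, and pass to frame $j-1$ at time $t_{j-1}$. By
Theorem~\ref{thm:structure}\,\emph{i}, it suffices to prove that
$\E\sup_{[1,2]}\|Sv\|^r\le C\|x\|^r$. By Jensen's inequality we may assume
$r\ge2$. We use $\|Sv\|\le\sum_n\omega_{n-1}|v_n|$ and Doob's inequality for
$e^{\pi_ns/2}v_n(s)$.

For $n\le0$ we get $\|\sup_{[0,2]}|v_n|\|_{L^r}\le C\|v_n(2)\|_{L^r}$, and
Lemma~\ref{lem:kernel} bounds the sum over these $n$. For $n\ge1$, cover
$[1,2]$ by $O(\rho^n)$ intervals of length at most $\rho^{-n}$. This gives
\[
\E\sup_{[1,2]}|v_n|^r\le C\rho^n\kappa(r)^n\|x\|^r\le C\|x\|^r,
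\]
because $\zeta(r)\ge\zeta(2)=2$. The weights $\omega_n$ are summable, so we
are done.
\end{proof}

The second shows that a slowly varying factor remains harmless in the rare
events that dominate the $p$-th moment. Given $p$, use the continuity of
$\kappa$ to fix $r=r(p)\ge2$ whose conjugate exponent $r'$ satisfies
$\kappa(pr')^{1/r'}\le\lambda^{1/2}\kappa(p)$.

\begin{lemma}\label{lem:slow}
Let $t\in[1,\bar t]$ and $t\le t'\le t+\rho^{-n}$. Let $Z\ge0$ be a random
variable such that
\begin{equation}\label{e:order}
\begin{gathered}
\E[Z\mid\F_{t_i}]\le C\kappa(p)^{n-i}\|Y_i\|^p\qquad(1\le i<n),\\
\E Z^{r'}\le C\kappa(pr')^n\|x\|^{pr'}.
\end{gathered}
\end{equation}
Let $\Gamma$ be adapted, with
$\|\Gamma_s-\Gamma_{s'}\|_{L^r}\le\Lambda|s-s'|^{1/2}$ on $[0,t']$. Then
\[
\E\bigl[|\Gamma_{t'}-\Gamma_{t_j}|\,Z\bigr]
\le C\Lambda\,\lambda^{-j/2}\kappa(p)^n\|x\|^p,\qquad0\le j<n.
\]
\end{lemma}

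\begin{proof}
Split the increment at the times $t_{j+1},\dots,t_{n-1}$. For the piece on
$[t_{i-1},t_i]$, condition on $\F_{t_i}$ and use H\"older's inequality and
Theorem~\ref{thm:structure}\,\emph{i}. Its contribution is at most
\[
C\Lambda\lambda^{-i}\kappa(p)^{n-i}\kappa(pr')^{i/r'}\|x\|^p
\le C\Lambda\lambda^{-i/2}\kappa(p)^n\|x\|^p .
\]
The piece on $[t_{n-1},t']$ obeys the same bound with $i=n$, by the second
hypothesis. Now sum over $i$.
\end{proof}

By Theorem~\ref{thm:structure}\,\emph{i}, applied in each frame,
\eqref{e:order} holds for $Z=|f(S^nv(t))|$ with $f\in\Cc_p$.

\section{Singularity spectrum}\label{sec:spectrum}

Define
\begin{equation}\label{e:D}
D(h)=1+\tfrac12\inf_{p>0}\bigl(ph-\zeta(p)\bigr),\qquad h_0=\zeta'(0+).
\end{equation}
By Theorem~\ref{thm:zeta}, $\zeta'$ is a decreasing bijection of $(0,\infty)$
onto $(0,h_0)$, and for $h=\zeta'(p)$ the infimum is attained at $p$. The
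function $D$ is continuous on $(0,\infty)$, strictly increasing up to $h_0$,
and equal to one from there on. Since $\zeta(2)=2$, we have
$D(\zeta'(2))=\zeta'(2)>0$. Since $\zeta(3)>2$, $D$ is negative near zero. So
$D$ has a unique zero $h_*$, and strict concavity gives
\[
0<h_*<\zeta'(2)<1<h_0<\infty .
\]
In this section and the next, $h(t)$ and $\varepsilon$ refer to $v$.

\begin{proposition}\label{prop:upper}
Almost surely the following hold. If $h'<h_*$ and $J\subset(0,\infty)$ is
compact, then $\sup_J|v_n|\le\lambda^{-nh'}$ for all large $n$. If $h\ge h_*$,
then $\dim\{t>0:h(t)\le h\}\le D(h)$.
\end{proposition}

\begin{proof}
By a change of frame it suffices to consider $[1,\bar t]$. Fix $p,h'>0$ and
set $s=1+\frac12(ph'-\zeta(p))$. Cover $[1,\bar t]$ by $O(\rho^n)$ intervals
of length $\rho^{-n}$. By Lemma~\ref{lem:sup} and Markov's inequality, the
expected number of those on which $\sup|v_n|\ge\lambda^{-nh'}$ is
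$O(\rho^{ns})$.

If $s<0$, almost surely there are none for large $n$. If $s\ge0$, we use that
a time with $h(t)<h'$ lies in such an interval for infinitely many $n$. The
expected sum of the $s'$-th powers of all their lengths is finite for
$s'>s$. So these times form a set of dimension at most $s$. Now let $p$ and
$h'$ range over the rationals.
\end{proof}

The lower bound will first be obtained with positive probability. The next
lemma makes it almost sure.

\begin{lemma}\label{lem:01}
Let $\mathcal P(J)$ be a universally measurable property of the trajectory on
an interval $J$. Assume that it passes to larger intervals, and that it is
unaffected by shifts of the shells and by translations and dilations of
time. Suppose that for each $\eta>0$ there are $\ell_0$ and $c>0$ with
\[
\Prob\bigl(\mathcal P([1,2])\bigr)\ge c\qquad
\text{whenever }\ell\le\ell_0\text{ and }|x_0|\ge\eta\|x\|>0 .
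\]
Then, for all $\ell$ and $x\ne0$, almost surely $\mathcal P(J)$ holds for
every interval $J\subset(0,\infty)$.
\end{lemma}

\begin{proof}
Fix $s>0$, condition on $\F_s$, and write $y=v(s)\in l^2$. By
Corollary~\ref{cor:finite} there is $\beta>0$ with
$\limsup_n\lambda^{\beta n}|y_n|=\infty$. For each $m$, choose $j=j(m)$
maximizing $n\mapsto|y_n|\lambda^{\beta\min(n-m,0)}$. Then
\[
|y_n|\le|y_j|\quad(n\ge j),\qquad
|y_n|\le\lambda^{\beta(j-n)}|y_j|\quad(n\le j).
\]
Hence $\|S^jy\|\le C_\beta|y_j|$. Also
$\lambda^{\beta j}|y_j|\ge\lambda^{\beta m}|y_m|$, so $j(m)$ is unbounded.

Passing to these frames, $\mathcal P([s+\rho^{-j},s+2\rho^{-j}])$ has
probability at least $c$ for infinitely many $j$. It therefore holds for
infinitely many $j$ with probability at least $c$. By Blumenthal's zero-one
law for the increments of $W$ after $s$, this probability is one. Let $s$
range over the rationals.
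\end{proof}

We will apply this to the property $\dim\{t\in J:h(t)=h\}\ge D(h)$. By
Frostman's lemma, it says that for each rational $d<D(h)$ there is a
probability measure $\mu$, carried by that Borel set, with
$\mu(I)\le C|I|^d$ for all intervals $I$. So it defines an analytic, hence
universally measurable, set of trajectories.

\begin{proposition}\label{prop:lower}
For each $h\in(h_*,h_0)$, the property $\dim\{t\in J:h(t)=h\}\ge D(h)$
satisfies the hypothesis of Lemma~\ref{lem:01}.
\end{proposition}

\begin{proof}
Let $h=\zeta'(p)$ and $\kappa=\kappa(p)$. Assume $\|x\|=1$, $|x_0|\ge\eta$ and
$\ell\le\ell_0$, with $\ell_0$ given by
Theorem~\ref{thm:structure}\,\emph{iii} for $\bar t=2$. The constants below do
not depend on $\ell$ or $x$. Consider the random measures
\[
\mu_n(dt)=\kappa^{-n}|v_n(t)|^p\,dt\quad\text{on }[1,2].
\]

\emph{Step 1: moments.} For $1<q\le2$ let
\[
d_q=1+\frac{\zeta(pq)-q\zeta(p)}{2(q-1)} .
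\]
Then $d_q\to D(h)>0$ as $q\downarrow1$, and we only consider $q$ with $d_q>0$.
We claim that, for every interval $J\subset[1,2]$ and all large $n$,
\begin{equation}\label{e:moments}
\E\mu_n(J)^q\le C|J|^{1+(q-1)d_q}.
\end{equation}
It suffices to take $|J|=\rho^{-m}$ with $2\le m<n$. Let $s<t$ be in $J$. If
$\rho^{-j}\le t-s\le\rho^{1-j}$ with $m<j<n$, then
Theorem~\ref{thm:structure}\,\emph{i} in frame $j$ gives
\[
\E\bigl[|v_n(t)|^p\mid\F_s\bigr]\le C\kappa^{n-j}\|S^jv(s)\|^p .
\]
If $t-s\le\rho^{1-n}$, the same bound holds with $j=n-1$. For $p\ge1$, compare
with the time $s+\rho^{1-n}$ using the martingale $e^{\pi_nt/2}v_n(t)$. For
$p<1$, apply Jensen's inequality to the case $p=1$. Integrating in $t$,
\[
\E\bigl[\mu_n(J\cap[s,2])\mid\F_s\bigr]\le
V:=C\sum_{j=m}^{n-1}(\rho\kappa)^{-j}\sup_J\|S^jv\|^p .
\]
The density of $\mu_n$ is adapted and $q-1\le1$. Conditional Jensen therefore
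gives
\[
\E\mu_n(J)^q=q\,\E\int_J\mu_n(J\cap[s,2])^{q-1}\mu_n(ds)
\le q\,\E\bigl[V^{q-1}\mu_n(J)\bigr].
\]
By H\"older's inequality, $\|\mu_n(J)\|_{L^q}\le C\|V\|_{L^q}$. (This is the
argument of Garsia's lemma.) Covering $J$ by intervals of length $\rho^{-j}$
and using Lemma~\ref{lem:sup},
\[
\|V\|_{L^q}\le C\sum_{j\ge m}(\rho\kappa)^{-j}
\bigl(\rho^{j-m}\kappa(pq)^j\bigr)^{1/q}
=C\rho^{-m/q}\sum_{j\ge m}\rho^{-j(q-1)d_q/q}.
\]
This proves~\eqref{e:moments}.

\emph{Step 2: a slow shell survives.} We find an integer $N$, a constant
$c_1>0$ and a ball $\mathcal B\subset H$ centred at $y_*=e_0+e_{-N}$ with the
following property. If $\ell'$ is sufficiently negative, $y\in\mathcal B$ is
admissible and $v'=\Phi^{\ell'}_{0,\cdot}y$, then
\begin{equation}\label{e:survive}
\liminf_n\kappa^{-n}\E\bigl[|v'_n(1)|^p;\ |v'_{-N}(1)|\ge\tfrac12\bigr]\ge c_1.
\end{equation}
Given $N\ge1$, take the radius so small that $\|y\|\le2$, $|y_0|\ge\|y\|/2$
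and $|y_{-N}|\ge3/4$ on $\mathcal B$. By
Theorem~\ref{thm:structure}\,\emph{iii}, without the restriction on
$v'_{-N}(1)$ the limit in~\eqref{e:survive} is at least a constant $2c_1$
independent of $N$.

The solution starting from $y_*$ has components bounded by $\sqrt2$. Apply
Doob's inequality and Lemma~\ref{lem:kernel} to the solution starting from
$y-y_*$. After reducing the radius, we get, with $r=r(p)$,
\[
\Bigl\|\sup_{[0,1]}|v'_i|\Bigr\|_{L^r}\le2\qquad\text{for }|i+N|\le1 .
\]
By~\eqref{e:linear} and the Burkholder--Davis--Gundy inequality,
$\Gamma=v'_{-N}$ satisfies the hypothesis of Lemma~\ref{lem:slow} with
$\Lambda=C\lambda^{-N}$, where $C$ does not depend on $N$. Hence
\[
\kappa^{-n}\E\bigl[|v'_n(1)|^p;\ |v'_{-N}(1)|<\tfrac12\bigr]
\le4\kappa^{-n}\E\bigl[|\Gamma_1-\Gamma_0|\,|v'_n(1)|^p\bigr]\le C\lambda^{-N}.
\]
We fix $N$ so that this is at most $c_1$, and~\eqref{e:survive} follows.

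\emph{Step 3: the times charged by $\mu_n$.} For $\delta>0$ let
\[
F_m^\delta=\bigl\{t\in[1,2]:|v_m(t)|\ge\lambda^{-m(h+\delta)}\bigr\}.
\]
We show that there is $c_2>0$, independent of $\delta$, with
\begin{equation}\label{e:charged}
\liminf_m\liminf_n\E\mu_n(F_m^\delta)\ge c_2 .
\end{equation}
Fix $t\in[1,2]$. Let $j=m+N$ and
$\mathcal O=\{zy:z\in\mathbb C\setminus\{0\},\ y\in\mathcal B\}$. Pass to frame
$j$ at time $t_j$, so that shell $m$ becomes shell $-N$. For large $m$,
\eqref{e:survive}, linearity and Fatou's lemma give
\begin{multline*}
\liminf_n\kappa^{-n}\E\bigl[|v_n(t)|^p;\ t\in F_m^\delta\bigr]\\
\ge2^{-p}c_1\kappa^{-j}\E\bigl[\|Y_j\|^p;\ Y_j\in\mathcal O,\
\|Y_j\|\ge4\lambda^{-m(h+\delta)}\bigr].
\end{multline*}
The last restriction is asymptotically irrelevant. Indeed, for $0<\theta<p$,
\[
\kappa^{-j}\E\bigl[\|Y_j\|^p;\ \|Y_j\|<4\lambda^{-m(h+\delta)}\bigr]
\le C\lambda^{j(\zeta(p)-\zeta(p-\theta)-\theta(h+\delta))},
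\]
and the exponent is negative for small $\theta$, since $h=\zeta'(p)$.

Choose a non-zero $f\in\Cc_p^\alpha$ with
$0\le f\le\|\cdot\|^p\mathbf 1_{\mathcal O}$. By Theorem~\ref{thm:structure},
$\kappa^{-j}\E f(Y_j)\to\nu(f)\Theta_p(\ell,t,x)\ge c$. Integrating in $t$ and
using Fatou's lemma twice, we get~\eqref{e:charged}.

\emph{Step 4: conclusion.} The masses $\mu_n([1,2])$ are bounded in $L^q$.
Along a subsequence, the pair $(v,\mu_n)$ therefore converges in law to a
pair $(v,\mu)$, possibly on a larger probability space. Here we use uniform
convergence of each component of $v$ and weak convergence of measures.

The bound~\eqref{e:moments} passes to $\mu$, first for open intervals and
then for all. If $d<d_q$ and $J$ runs over the dyadic intervals of length
$2^{-m}$, then
\begin{equation}\label{e:billingsley}
\E\sum_J\mu(J)\mathbf 1_{\{\mu(J)>|J|^d\}}
\le\sum_J|J|^{-(q-1)d}\,\E\mu(J)^q\le C2^{-m(q-1)(d_q-d)}.
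\end{equation}
By Borel--Cantelli and Billingsley's lemma~\cite{BP}, almost surely $\mu$
vanishes on all Borel sets of dimension less than $D(h)$.

The sets $F_m^\delta$ are closed, and the measure of $F_m^\delta$ is an upper
semicontinuous function of the pair. By uniform integrability
and~\eqref{e:charged}, $\liminf_m\E\mu(F_m^\delta)\ge c_2$ for every $\delta$.
Choose $\delta_m\to0$ so slowly that $\E\mu(F_m^{\delta_m})\ge c_2/2$ for large
$m$, and let $F=\limsup_mF_m^{\delta_m}$. Then $\E\mu(F)\ge c_2/2$.
By~\eqref{e:moments} and H\"older's inequality, $\Prob(\mu(F)>0)\ge c$.

On $F$ we have $h(t)\le h$. By Proposition~\ref{prop:upper}, the set
$\{h(t)<h\}$ is a countable union of sets of dimension less than $D(h)$, so it
is $\mu$-null. Thus, with probability at least $c$, the measure $\mu$ charges
$\{h(t)=h\}$. This set then has dimension at least $D(h)$.
\end{proof}

\begin{theorem}\label{thm:spectrum}
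Let $x\ne0$. Almost surely, for every interval $J\subset(0,\infty)$,
\[
\inf_{t\in J}h(t)=h_*,\qquad
\dim\{t\in J:h(t)\le h\}=D(h)\quad\text{for all }h>h_* .
\]
For each $h\in(h_*,h_0)$, almost surely $\dim\{t\in J:h(t)=h\}=D(h)$ for every
$J$. For each $t>0$, almost surely $h_0\le h(t)<\infty$.
\end{theorem}

\begin{proof}
The statement on level sets follows from Propositions~\ref{prop:upper}
and~\ref{prop:lower} and Lemma~\ref{lem:01}. Apply it to all rational
$h\in(h_*,h_0)$ at once. The continuity of $D$ and
Proposition~\ref{prop:upper} then give the first statement. For fixed $t$,
Theorem~\ref{thm:structure} and Borel--Cantelli give $h(t)\ge\zeta(p)/p$ for
every $p$. Let $p\downarrow0$ and recall Corollary~\ref{cor:finite}.
\end{proof}

\section{Anomalous dissipation}\label{sec:dissipation}

By Proposition~\ref{prop:upper}, the series $|v(t)|_2^2=\sum_nX_n(t)$
converges locally uniformly on $(0,\infty)$. So the energy is continuous
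there. It is continuous at zero by Fatou's lemma and $|v(t)|_2\le|x|_2$. It is
non-increasing, because the flow consists of contractions. The measure
$\varepsilon$ is therefore well defined and has no atoms.

\begin{theorem}\label{thm:dissipation}
Let $x\ne0$. For all $q,t>0$,
\[
\E\,\varepsilon([t,t+r])^q\asymp r^{\zeta(2q)/2}\qquad\text{as }r\downarrow0 .
\]
Almost surely $\varepsilon$ charges every interval, is carried by a set of
dimension $\zeta'(2)$, and vanishes on all Borel sets of smaller dimension.
\end{theorem}

\begin{proof}
Summing~\eqref{e:energy} over $n\le0$ gives
\[
\varepsilon([1,2])\le\sum_{n\ge1}X_n(1)+\int_1^2\gamma_0(X_0-X_1)\,ds
+\M_0(2)-\M_0(1).
\]
By Lemma~\ref{lem:kernel} and the Burkholder--Davis--Gundy inequality,
\begin{equation}\label{e:epsupper}
\E\,\varepsilon([1,2])^q\le C_q\|x\|^{2q},
\end{equation}
uniformly in $\ell$. This holds first for large $q$, and then for all $q>0$ by
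Jensen's inequality. On the other hand, \eqref{e:flux} holds for every finite
$\ell$ and admissible $x$. With $f(y)=|y_0|^2$, Theorem~\ref{thm:structure}
and Corollary~\ref{cor:two} give
\[
\E\,\varepsilon([1,2])=(1-\rho^{-1})\,\bar\nu(f)\int_1^2\Theta_2(\ell,s,x)\,ds .
\]
By Theorem~\ref{thm:structure}\,\emph{iii} and the Paley--Zygmund inequality,
for each $\eta>0$ there are $\ell_0$ and $c>0$ such that
\begin{equation}\label{e:epslower}
\Prob\bigl(\varepsilon([1,2])\ge c\|x\|^2\bigr)\ge c
\qquad\text{if }\ell\le\ell_0\text{ and }|x_0|\ge\eta\|x\| .
\end{equation}
Lemma~\ref{lem:01} now shows that $\varepsilon$ charges every interval.

Let $t\in[1,\bar t]$ and pass to frame $n$ at time $t_n$. The interval
$[t,t+\rho^{-n}]$ becomes $[1,2]$. By~\eqref{e:epsupper} and
Theorem~\ref{thm:structure}\,\emph{i},
\begin{equation}\label{e:epsmoments}
\E\,\varepsilon([t,t+\rho^{-n}])^q\le C\,\E\|Y_n\|^{2q}
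\le C\kappa(2q)^n\|x\|^{2q}.
\end{equation}
By~\eqref{e:epslower}, for large $n$ the left side is at least
$c\,\E g(Y_n)$, where $g(y)=\|y\|^{2q}(|y_0|/\|y\|-\frac12)^+$. By
Theorem~\ref{thm:structure}, this is at least a positive multiple of
$\kappa(2q)^n=(\rho^{-n})^{\zeta(2q)/2}$. Monotonicity in $r$ and a change of
frame give the first assertion.

It remains to find the dimension. We have
\[
\zeta(2q)/2-1=(q-1)\bigl(\zeta'(2)+o(1)\bigr)\qquad\text{as }q\to1 .
\]
We use~\eqref{e:epsmoments} as in~\eqref{e:billingsley}. With $q>1$ close to
one, we bound the mass of the dyadic intervals with $\varepsilon(J)>|J|^d$,
for $d<\zeta'(2)$. With $q<1$ close to one, the same computation bounds the
mass of those with $\varepsilon(J)<|J|^d$, for $d>\zeta'(2)$. Both bounds are
summable over the generations. Hence, almost surely,
$\log\varepsilon(J)/\log|J|\to\zeta'(2)$ along the dyadic intervals shrinking
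to $\varepsilon$-almost every point. Billingsley's lemma concludes the proof.
\end{proof}

\section{Applications to the GOY and Sabra models}\label{sec:applications}

The noises of the two models differ from each other and from that
of~\eqref{e:linear}. Their effect on the shell energies is nevertheless the
same. Equation~\eqref{e:energy} describes a Brownian energy process with
inhomogeneous rates, and the following proof uses its duality with the
inclusion process, due to Giardin\`a \emph{et al.}~\cite{GKRV}.

\begin{lemma}\label{lem:unique}
Let $(X_n)_{n\ge1}$ be continuous, adapted and non-negative, with $\sum_nX_n$
bounded by a constant. Suppose that~\eqref{e:energy} holds with $\ell=1$, for
orthogonal continuous martingales with the stated brackets. Then, given
$\F_s$, the process $X(s+\cdot)$ has the law of $(|v_n|^2)$, where $v$ has
boundary $1$ and datum $x_n=\sqrt{X_n(s)}$.
\end{lemma}

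\begin{proof}
For a finitely supported multi-index $\eta$, let
$\varphi_\eta=\prod_nX_n^{\eta_n}/\eta_n!$. By It\^o's formula its drift is
\begin{multline*}
(\mathcal Q\varphi)_\eta=\sum_n\gamma_n\Bigl[
\eta_n(\eta_{n+1}+1)\bigl(\varphi_{\eta-e_n+e_{n+1}}-\varphi_\eta\bigr)\\
+\eta_{n+1}(\eta_n+1)\bigl(\varphi_{\eta+e_n-e_{n+1}}-\varphi_\eta\bigr)\Bigr].
\end{multline*}
This is a finite sum, and it preserves the degree $|\eta|$. Also
$\sum_{|\eta|=m}\varphi_\eta=(\sum_nX_n)^m/m!$ is bounded.

Fix an event in $\F_s$. On it, compare the expectation of $\varphi_\eta$ at
time $s+t$ with the one predicted by the linear system. Let $z_\eta$ be the
Laplace transform in $t$ of the difference, at $\beta>0$. Then
$\beta z=\mathcal Qz$, and $z$ is summable over $|\eta|=m$. If $z$ took a
positive value there, it would attain a positive maximum, at which
$\mathcal Qz\le0$. This is a contradiction, and the same applies to $-z$.
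Thus all moments agree, and so do the conditional laws at each fixed time.
This holds for every $s$, and also for $(|v_n|^2)$ itself. Iteration
identifies the finite-dimensional distributions.
\end{proof}

We can now prove the main result. Recall that $\zeta$, $D$, $h_*$ and $h_0$
depend only on $\lambda$, and that $\zeta$ is described by
Theorem~\ref{thm:zeta} and Corollary~\ref{cor:two}.

\begin{theorem}\label{thm:main}
Let $u$ be a Leray solution of the stochastic GOY or Sabra
model~\eqref{e:model}, with datum $u^0\in l^2\setminus\{0\}$.
\begin{enumerate}[\hspace{1em}\it i.]
\item For all $p,t>0$ there is $C_p(t)\in(0,\infty)$ such that
\[
\lim_{n\to\infty}k_n^{\zeta(p)}\,\E|u_n(t)|^p=C_p(t).
\]
More generally, if $f$ is continuous and homogeneous of degree $p$ on
$[0,\infty)^{m+1}$, then
\[
\lim_{n\to\infty}k_n^{\zeta(p)}\,\E f\bigl(|u_n(t)|,\dots,|u_{n+m}(t)|\bigr)
=C_p(t)\,R_p(f),
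\]
where $R_p(f)$ depends only on $\lambda$, $p$ and $f$.
\item Almost surely, for every interval $J\subset(0,\infty)$, we have
$\inf_Jh(t)=h_*$ and
\[
\dim\{t\in J:h(t)\le h\}=1+\tfrac12\inf_{p>0}\bigl(ph-\zeta(p)\bigr)
\qquad\text{for all }h>h_* .
\]
For each $h\in(h_*,h_0)$, almost surely the same formula holds for
$\{t\in J:h(t)=h\}$. For each $t>0$, almost surely $h_0\le h(t)<\infty$.
\item Almost surely the energy is continuous and strictly decreasing. The
measure $\varepsilon$ is carried by a set of dimension $\zeta'(2)\in(0,1)$,
and it vanishes on Borel sets of smaller dimension. For all $q,t>0$,
\[
\E\,\varepsilon([t,t+r])^q\asymp r^{\zeta(2q)/2}\qquad\text{as }r\downarrow0 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Rescaling time, we assume $\sigma=1$. Denote the underlying probability by
$P$, and fix a finite time horizon. Set
\begin{align*}
g_n&=au^*_{n+2}-c\lambda^{-1}u^*_{n-1},&g'_n&=0&&\text{for GOY},\\
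g_n&=au_{n+2},&g'_n&=c\lambda^{-1}u_{n-1}&&\text{for Sabra}.
\end{align*}
Using $b=-a-c$, one checks in both cases that
\[
B_n(u)=i\bigl(k_nu^*_{n+1}g_n-k_{n-1}u^*_{n-1}g_{n-1}\bigr)
-i\bigl(k_nu_{n+1}g_n'^*+k_{n-1}u_{n-1}g'_{n-1}\bigr).
\]
As in~\cite{BM}, the non-linearity is thus absorbed by the new noises
\[
d\tilde w_n=dw_n+\sigma_1^{-1}g_n\,dt,\qquad
d\tilde w'_n=dw'_n+\sigma_2^{-1}g'_n\,dt,
\]
the second being used only for Sabra. By the Leray property,
$\sum_n(|g_n|^2+|g'_n|^2)$ is bounded by a constant. Girsanov's theorem gives a
measure $Q$, equivalent to $P$ up to the horizon, under which the new noises
are independent Brownian motions. The density $G_s$ of $P$ with respect to
$Q$ on $\F_s$ is the stochastic exponential of a continuous $Q$-martingale
whose bracket has bounded derivative. Hence, for every $r\ge2$,
\begin{equation}\label{e:density}
\|G_s-G_{s'}\|_{L^r(Q)}+\|\log G_s-\log G_{s'}\|_{L^r(Q)}\le C_r|s-s'|^{1/2}.
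\end{equation}

Under $Q$, It\^o's formula shows that $X_n=|u_n|^2$ satisfies~\eqref{e:energy}
with $\ell=1$ and
\[
d\M_n=2k_n\operatorname{Re}\bigl(-i\sigma_1u^*_{n+1}u^*_n\,d\tilde w_n
-i\sigma_2u^*_{n+1}u_n\,d\tilde w'_n\bigr).
\]
These martingales are orthogonal, and
$d\langle\M_n\rangle=2k_n^2X_nX_{n+1}dt$. Continue $X$ beyond the horizon by
the energies of~\eqref{e:linear}, with independent noise.
Lemma~\ref{lem:unique} then applies. Consequently all our results about the
moduli $|v_n|$, including their conditional forms and Lemma~\ref{lem:slow},
hold for $|u_n|$ under $Q$. The horizon is arbitrary, so
Theorems~\ref{thm:spectrum} and~\ref{thm:dissipation} give the almost sure
statements in \emph{ii} and \emph{iii}.

We turn to the moments. After a change of frame we may assume $t\ge1$, with
some finite boundary $\ell$. Define $Y_j$ from the vector of moduli $(|u_n|)$.
First let $f$ be Lipschitz on the unit sphere. We regard it as the element
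$y\mapsto f(|y_0|,\dots,|y_m|)$ of $\Cc_p^\alpha$, and put $Z_n=f(S^nu(t))$. By
Lemma~\ref{lem:slow} and~\eqref{e:density},
\[
\kappa^{-n}\E^PZ_n=\kappa^{-n}\E^Q[G_tZ_n]
=\kappa^{-n}\E^Q[G_{t_j}Z_n]+O(\lambda^{-j/2}),
\]
uniformly in $n>j$. Condition on $\F_{t_j}$ and apply
Theorem~\ref{thm:structure} in frame $j$. By dominated convergence, the main
term tends as $n\to\infty$ to
\[
\bar\nu(f)\,\kappa^{-j}\,\E^Q\bigl[G_{t_j}\Theta_p(\ell-j,1,Y_j)\bigr].
\]
Taking $f_0(y)=|y_0|^p$, for which $\bar\nu(f_0)>0$, we see that the factor
multiplying $\bar\nu(f)$ is a Cauchy sequence in $j$. So both limits in
\emph{i} exist and are finite, with $R_p(f)=\bar\nu(f)/\bar\nu(f_0)$. Uniform
approximation on the sphere extends this to continuous $f$.

To see that $C_p(t)>0$, take $Z_n=|u_n(t)|^p$. For large $n$,
Theorem~\ref{thm:structure} gives $\E^QZ_n\asymp\kappa^n$. Lemma~\ref{lem:slow},
with $\Gamma=\log G$ and $j=0$, gives $\E^Q[Z_n|\log G_t|]\le C\kappa^n$. By
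Jensen's inequality for the measure $Z_n\,dQ/\E^QZ_n$,
\begin{equation}\label{e:jensen}
\E^PZ_n\ge\E^QZ_n\,\exp\Bigl(\frac{\E^Q[Z_n\log G_t]}{\E^QZ_n}\Bigr)
\ge C^{-1}\kappa^n .
\end{equation}

Finally let $t'=t+\rho^{-n}$ and $Z_n=\varepsilon([t,t'])^q$.
By~\eqref{e:epsmoments}, applied in each frame, $Z_n$
satisfies~\eqref{e:order} with $p=2q$. Theorem~\ref{thm:dissipation} gives
$\E^QZ_n\asymp\kappa(2q)^n$. Lemma~\ref{lem:slow}, with $\Gamma=G$ and $j=0$,
yields the upper bound for $\E^PZ_n$. The argument of~\eqref{e:jensen}, with
$t'$ in place of $t$, yields the lower bound. This completes the proof of
\emph{iii}.
\end{proof}

\begin{remark}
Since $h_0>1$, at each fixed positive time the sum $\sum_nk_n^2|u_n(t)|^2$ is
almost surely finite. Its mean is infinite, because $\zeta(2)=2$. The set of
times at which it diverges is dense and has dimension $D(1)\in(0,1)$. This set
carries all the dissipation: in the other case the fluxes would not account
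for a loss of energy, as the following computation shows. By~\eqref{e:flux}
and Theorem~\ref{thm:structure} the loss is governed by the order $p=2$, whose
associated exponent is $\zeta'(2)<1$. We record this last point only as an
interpretation of Theorem~\ref{thm:main}, and make no use of it.
\end{remark}

\begin{remark}
Taking $a=b=c=0$ and $\sigma_2=0$, and replacing $\lambda$ by
$\lambda^{1-\xi/2}$, equation~\eqref{e:model} becomes the passive scalar shell
model of~\cite{BBW} with roughness parameter $\xi\in[0,2)$, without forcing or
diffusion. Theorem~\ref{thm:main} therefore also proves anomalous scaling of
every positive order for that model, for all such $\xi$.
\end{remark}

\end{document}
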